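# Almgren minimal sets near simplex cones: regularity and rigidity in every dimension and codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caselli and Lihn proved that a two-dimensional Almgren minimal set in $\mathbb R^3$ that is close to the tetrahedral cone contains a tetrahedral point. We prove the corresponding theorem, with a $C^{1,\alpha}$ parametrization, for almost minimal sets of any dimension and codimension, near every regular simplex cone and every cylinder over one. We also classify the entire two-dimensional minimal sets in $\mathbb R^n$ of density less than 2.

## 1. Results

Fix integers $2\le d<n$ and $\kappa\in(0,1]$. Let $E$ be relatively closed in an open set $U\subset\mathbb R^n$, of locally finite $\mathcal H^d$ measure, and equal to the support of $\mathcal H^d|_E$. We call $E$ *$\Lambda$-almost minimal* if
$$\mathcal H^d(E\cap\bar B)\le\mathcal H^d(\varphi(E\cap\bar B))+\Lambda r^{d+\kappa}$$
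for every closed ball $\bar B\subset U$ of radius $r$ and every Lipschitz $\varphi:\bar B\to\bar B$ fixing $\partial B$ pointwise. It is *minimal* if $\Lambda=0$. Put
$$d_{z,r}(E,F)=r^{-1}\max\Big\{\sup_{E\cap B_r(z)}\operatorname{dist}(\cdot,F),\ \sup_{F\cap B_r(z)}\operatorname{dist}(\cdot,E)\Big\}.$$

For $2\le q\le d+2$, split $\mathbb R^n=V\oplus L\oplus N$ orthogonally, with $\dim V=q-1$ and $\dim L=d+2-q$. Let $H=V\oplus L$. Choose $a_1,\dots,a_q\in V$ with $\sum a_i=0$ such that all $a_{ij}=a_i-a_j$, $i\ne j$, are unit vectors. The *simplex cone* is
$$C_q=\{z\in H:\ \max_i a_i\cdot z\text{ is attained at least twice}\}.$$
Thus $C_2$ is a plane, $C_3$ is the triple junction, and $C_4=T\times\mathbb R^{d-2}$, where $T$ is the tetrahedral cone. All these cones are minimal, by the paired calibrations of [LM]. A *copy* of $C_q$ is its image under an isometry of $\mathbb R^n$.

**Theorem A.** *There is $\alpha=\alpha(n,\kappa)>0$ such that for every $\tau\in(0,1/10)$ there is $\varepsilon>0$ with the following property. If $E$ is $\varepsilon$-almost minimal in $B_1$ and $d_{0,1}(E,C_q)\le\varepsilon$, then there is $\Psi:B_{1/4}\to\mathbb R^n$ with*
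$$\|\Psi-\mathrm{id}\|_{C^{1,\alpha}}\le\tau,\qquad E\cap B_{1/4}=\Psi^{-1}(C_q).$$
*At each $z\in E\cap B_{1/4}$ the tangent cone of $E$ is unique and congruent to that of $C_q$ at $\Psi(z)$. In particular, the points of type $C_q$ form a $C^{1,\alpha}$ manifold of dimension $d+2-q$ that passes within $\tau$ of the origin.*

No topological hypothesis is made, and no singular point is assumed to exist.

**Corollary B.**

1. *A minimal set in $\mathbb R^n$ that has a copy of $C_q$ as a blow-down is itself a copy of $C_q$.*
2. *If $n=d+1$, then outside a relatively closed set of Hausdorff dimension at most $d-3$, an almost minimal set is locally $C^{1,\alpha}$-diffeomorphic to $C_2$, $C_3$ or $C_4$.*

**Theorem C.** *For every $n$, a nonempty two-dimensional minimal set in $\mathbb R^n$ with density at infinity less than $2$ is a plane, a triple junction or a tetrahedral cone. For $n\ge4$ there is a smooth, nonconical minimal set with density at infinity $2$.*

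### Previous results

- For $d=2$, $n=3$, Taylor [T] showed that the minimal cones are $C_2,C_3,C_4$ and proved regularity near each point. David [D1, D2] extended much of this to $d=2$ and any $n$. Near $T$, these results need a point of the right density to be given.
- Caselli and Lihn [CL] produced that point when $(d,n,q)=(2,3,4)$, and classified the entire minimal sets in $\mathbb R^3$.
- The case $q=2$ is due to Almgren [Alm] and Allard [All]. For minimal sets, $q=3$ is due to Simon [S1].
- Colombo, Edelen and Spolaor [CES] treated $q=4$ for varifolds of bounded mean curvature under a "no holes" hypothesis, which postulates points of high density. They verified it in codimension one, assuming an associated cycle structure.
- White [W1] announced a structure theorem like Corollary B(2). I know of no published proof.

To my knowledge, Theorem A and Corollary B(1) are new for $q=4$ whenever $(d,n)\ne(2,3)$, and for every $q\ge5$, even for minimal sets. For $q\geq5$ I know of no earlier regularity theorem. Lemma 8 below also answers the question in [CES, §2.2] of whether $T$ has the least density among polyhedral cones in every codimension.

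### Method

The main step is a rigidity theorem for entire minimal sets, Proposition 4. A Liouville theorem reduces it to codimension one, in the spirit of the codimension bounds of Colding and Minicozzi. The retraction idea of [CL], extended to all dimensions, then shows that the set separates space. The Gaussian multi-bubble theorem of Milman and Neeman [MN] identifies the set.

Decay follows by a scaling argument modelled on [S2]. The final parametrization is a Reifenberg-type construction, as in [DDT].

## 2. Preliminaries

Constants $c$ depend only on $n$, $\kappa$ and any fixed test functions. We write $\pi_P$ for orthogonal projection onto the direction of a plane $P$, and $\pi_T$ for projection onto the approximate tangent plane of the set being integrated over. Let $\Theta(E,z,r)=\mathcal H^d(E\cap B_r(z))/(\omega_dr^d)$ and $\Theta_q=\Theta(C_q,0,1)$.

We use the following facts from [Alm] and [D1, §§2–7].

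**(F1)** Almost minimal sets are rectifiable and locally Ahlfors regular. Suppose $E_k$ is $\Lambda_k$-almost minimal, $\Lambda_k\to0$, and $E_k\to E$ locally in Hausdorff distance. Then $E$ is minimal and $\mathcal H^d|_{E_k}\rightharpoonup\mathcal H^d|_E$.

**(F2)** For $z\in E$, the function $e^{c\Lambda r^\kappa}\Theta(E,z,r)$ is nondecreasing while $\Lambda r^\kappa$ is small and $B_{4r}(z)\subset U$. A minimal set is a stationary varifold. Its density ratios are therefore monotone about every centre, and constant only for cones.

For a sequence as in (F1), compare $E_k$ with $(\mathrm{id}+tX)(E_k)$ and optimize in $t$. For $X$ supported in a fixed compact set, this gives
$$\int_{E_k}\operatorname{div}_TX=O(\sqrt{\Lambda_k})\,\|X\|_{C^1}.\tag{1}$$
Taking $X=\phi^2\pi_P^\perp(z-z_0)$ with $z_0\in P$ gives the usual Caccioppoli inequality
$$\int_{E_k}\phi^2|\pi_T-\pi_P|^2\le c\int_{E_k}|\nabla\phi|^2\operatorname{dist}(\cdot,P)^2+O(\sqrt{\Lambda_k}).\tag{2}$$

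The *face* $F_{ij}$ of $C_q$ is the convex cone where the indices $i,j$ are both maximal. It spans $P_{ij}=H\cap a_{ij}^\perp$. On an *open face* exactly two indices are maximal, and on an *edge* exactly three. Along an edge three faces meet, with inward unit conormals satisfying $n_1+n_2+n_3=0$. We call $L$ the *spine*. Near a point where exactly $p$ indices are maximal, $C_q$ agrees with a copy of $C_p$ whose spine contains that point.

Let $\mathcal C$ be the set of all copies of $C_2,\dots,C_{d+2}$, and put $C_1=\emptyset$. A *Killing field* $Z$ is an affine vector field with skew derivative. Its time-one flow is $e^Z$, and $Z^\perp$ denotes its normal part on each face.

**Lemma 1.**

(a) *A nonempty limit of members of $\mathcal C$ belongs to $\mathcal C$.*

(b) *If $\rho=\operatorname{dist}(z,L)>0$, then $C_q$ agrees in $B_{\rho/c}(z)$ with a copy of $C_{q-1}$.*

(c) *If $K\in\mathcal C$ and $\delta=d_{0,1}(K,C_q)$ is small, then $K=e^Z(C_q)$ in $B_{9/10}$ for a Killing field $Z$ with*
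$$\sup_{B_1}|Z|\le c\sup_{C_q\cap B_{1/2}}|Z^\perp|\le c^2\delta.$$
*If $K$ is a copy of $C_q$, then $K=e^Z(C_q)$ everywhere.*

*Proof.* A member of $\mathcal C$ is the subset of an affine $(d+1)$-plane where $\max_i(a_i'\cdot z+b_i)$ is attained twice. Here the $a_i'$ are parallel to that plane, have sum zero and mutual distances one, and $\max b_i=0$. Along a sequence, let these data converge and discard the indices with $b_i\to-\infty$. This proves (a).

In (b), either the ball misses $H$, or an index minimizing $a_i\cdot z$ is nowhere maximal in the ball and can be discarded.

For (c), take a sequence with $\delta\to0$ and convergent data. In the limit exactly $q$ indices are maximal at $0$. No other index is maximal anywhere in $B_1$, since every cell of the limit that meets $B_1$ has $0$ in its closure. Hence $K=g(C_q)$ in $B_{9/10}$, with isometries $g\to\mathrm{id}$.

Modulo the stabilizer of $C_q$, we may take $g=e^Z$ with $Z$ in a fixed complement of the stabilizer's Lie algebra. If $Z^\perp=0$, the flow of $Z$ preserves every $P_{ij}$, hence every face. So $\sup|Z^\perp|$ is a norm on this complement. On compact subsets of the open faces,
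$$\operatorname{dist}(e^Zz,C_q)=|Z^\perp(z)|+O(\|Z\|^2),$$
which gives the estimate. Finally, two copies of $C_q$ that agree near a spine point are equal. ∎

## 3. A Liouville theorem for Jacobi fields

A *field* on $C_q$ is a family of maps $u:F_{ij}\to P_{ij}^\perp$. Near an edge, parametrize the three faces by $y+tn_m$, with $y$ in the edge and $t\ge0$. Regard $u$ as a single map $\mathbf u(y,t)\in\bigoplus_{m=1}^3P_m^\perp$, and let
$$S=\{(\pi_{P_m}^\perp e)_{m=1}^3:\ e\in\mathbb R^n\}.$$
A field is *admissible* if it is $H^1_{\rm loc}$ on each closed face and its edge traces lie in $S$. It is a *Jacobi field* if also $\int\nabla u\cdot\nabla v=0$ for all compactly supported admissible $v$.

For a Jacobi field, the $S$-component of $\mathbf u$ extends harmonically by even reflection, and the $S^\perp$-component by odd reflection. So $u$ is harmonic, smooth up to the edges, and satisfies
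$$\mathbf u\in S,\qquad\partial_t\mathbf u\in S^\perp\qquad\text{at }t=0.\tag{3}$$
Explicitly, (3) says two things:

- Each $N$-component is continuous across edges, and its three conormal derivatives sum to zero.
- The scalars $u_{ij}=u\cdot a_{ij}=-u_{ji}$ satisfy $u_{ij}+u_{jk}+u_{ki}=0$ and $\partial_tu_{ij}=\partial_tu_{jk}=\partial_tu_{ki}$.

The set $\mathcal Z$ where at least four indices are maximal has codimension two in the faces. By Hardy's inequality, the usual logarithmic cutoffs $\zeta_s$ vanishing near $\mathcal Z$ satisfy $\zeta_sv\to v$ in $H^1_{\rm loc}$ for every $v\in H^1_{\rm loc}$.

It follows that a locally bounded harmonic field that is smooth up to the edges and satisfies (3) is a Jacobi field. Indeed, the inequality $\int\phi^2|\nabla u|^2\le4\int|u|^2|\nabla\phi|^2$ and the weak equation hold for test functions vanishing near $\mathcal Z$, and the cutoffs remove that restriction.

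**Proposition 2.** *There is $\alpha_0=\alpha_0(n)>0$ such that every Jacobi field on $C_q$ with $|u(z)|=O((1+|z|)^{1+\alpha_0})$ equals $Z^\perp$ for a Killing field $Z$.*

*Proof.* The Dirichlet form on admissible fields on $C_q\cap\partial B_1$ has discrete spectrum, by Rellich's theorem on each face. Let $\phi_l$ be an orthonormal eigenbasis, with eigenvalues $\mu_l(\mu_l+d-2)$ and $0\le\mu_l\to\infty$. Each $r^{\mu_l}\phi_l$ is a Jacobi field. The singular radial solutions have infinite energy, so a Jacobi field in a ball about $0$ satisfies
$$u=\sum c_lr^{\mu_l}\phi_l,\qquad r^{-d}\int_{B_r}|\nabla u|^2=\sum c_l^2\mu_lr^{2\mu_l-2}.\tag{4}$$

We prove two statements by induction on $q$. Both are classical for $q=2$.

**(I$_q$)** A Jacobi field homogeneous of degree $\mu\in[0,1]$ is affine on each face.

**(II$_q$)** If $z$ lies in an open face and $u$ is a Jacobi field in $B_r(z)$, then $|\nabla u(z)|^2\le cr^{-d}\int_{B_r(z)}|\nabla u|^2$.

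*(I$_q$) and (II$_{q-1}$) imply (II$_q$).* By (I$_q$), no $\mu_l$ lies in $(0,1)$. So the energy average in (4) is nondecreasing in $r$, about any spine point. Let $z'$ be the spine point nearest $z$, and let $\rho=|z-z'|$. Lemma 1(b) and (II$_{q-1}$) give the estimate with $\min(\rho,r)$ in place of $r$. This suffices if $\rho\ge r/4$. Otherwise use monotonicity between $B_{2\rho}(z')$ and $B_{r/2}(z')$.

*(II$_{q-1}$) implies (I$_q$).* The case $\mu=0$ is immediate from (4), so let $\mu>0$. By difference quotients and the Caccioppoli inequality, derivatives of $u$ along $L$ are Jacobi fields of degree $\mu-1$. By (4) they vanish if $\mu<1$, and are constant on faces if $\mu=1$. Subtracting a Jacobi field that is linear in the $L$ variables, we may assume that $u$ is invariant along $L$.

We now work on the cone $C_q\cap V$, of dimension $m=q-2$. If $m=1$, harmonic functions on its faces are affine.

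Let $m=2$. For $\mu=1$ the claim is automatic, so let $0<\mu<1$. The link is the complete graph on four vertices, with arcs of length $\ell=\arccos(-1/3)$. Suppose $f''=-\mu^2f$ on the arcs, $f$ is continuous, and its outgoing derivatives sum to zero at each vertex. Solving on each arc shows that the vertex values satisfy
$$\sum_{j\ne i}f_j=3\cos(\mu\ell)f_i.$$
The adjacency eigenvalues are $3$ and $-1$, whereas $-1<3\cos\mu\ell<3$. Hence $f=0$.

This applies to the $N$-components of $u$. It also applies to the derivative of $u_{ij}$ along the unit tangent $x\times a_{ij}$, which is symmetric in $i,j$. Indeed, at a vertex $x$ the three tangents for $ij,jk,ki$ are all outgoing or all incoming, so (3) gives the required vertex conditions. Thus $u=0$.

Let $m\ge3$ and $f=|\nabla u|^2$. By (II$_{q-1}$), $f$ is locally bounded away from $0$. On the faces, $\Delta f=2|\nabla^2u|^2$. On an edge, $\partial_t^2\mathbf u=-\Delta_y\mathbf u\in S$, so (3) gives
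$$\tfrac12\partial_t|\nabla\mathbf u|^2=\langle\partial_t\mathbf u,\partial_t^2\mathbf u\rangle+\langle\nabla_y\mathbf u,\nabla_y\partial_t\mathbf u\rangle=0.$$
Hence $2\int\phi|\nabla^2u|^2=-\int\nabla f\cdot\nabla\phi$ for test functions $\phi$ vanishing near $\mathcal Z$.

Replacing $\phi$ by $\phi^2$ gives $\int\phi^2|\nabla^2u|^2\le4\int f|\nabla\phi|^2$. The cutoffs $\zeta_s$ now show that $\nabla^2u\in L^2_{\rm loc}$ away from $0$. They also show that the identity holds for radial $\phi\ge0$ supported in an annulus. Since $f$ has degree $2\mu-2$, the identity becomes
$$\int\phi|\nabla^2u|^2=(\mu-1)(2\mu+m-4)\int\phi f/r^2.$$
If $\mu=1$, the Hessian vanishes. If $\mu<1$ and $f\not\equiv0$, use $|\nabla^2u|^2\ge|\partial_r\nabla u|^2=(\mu-1)^2f/r^2$. This gives $\mu\le3-m\le0$, a contradiction. The induction is complete.

Choose $\alpha_0$ so that no $\mu_l$ lies in $(1,1+\alpha_0]$. By (4), a field as in the proposition is affine on each face. It remains to find $Z$. This is trivial for $q=2$, so let $q\ge3$.

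By (3), an $N$-component agrees on the three faces at the edge $ijk$ with a single affine function $\ell_{ijk}$ on $H$. For distinct $i,j,k,l$, the differences
$$\ell_{ijk}-\ell_{ijl},\qquad\ell_{ijl}-\ell_{ikl},\qquad\ell_{ikl}-\ell_{ijk}$$
are multiples of the independent linear forms $a_{ij},a_{il},a_{ik}$. They sum to zero, so they vanish. Thus the $N$-part of $u$ is the restriction of one affine map $W':H\to N$.

Extend $u_{ij}$ affinely to $H$, constant in the direction $a_{ij}$. By (3) and $n_1+n_2+n_3=0$, we have $u_{ij}+u_{jk}+u_{ki}=0$ on all of $H$. Hence $u_{ij}=a_{ij}\cdot W$ for an affine map $W:H\to V$. Since $a_{ij}\cdot DW\,a_{ij}=0$ for all $i,j$, polarization shows that $DW|_V$ is skew. After adding a suitable $L$-valued linear map, which is tangent to every face, $W+W'$ extends to a Killing field. ∎

From now on $\alpha=\min(\alpha_0,\kappa/4)$.

## 4. Rigidity of entire minimal sets

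**Lemma 3 (separation).** *Let $n=d+1$. If $E$ is minimal in $B_3$ and $d_{0,3}(E,C_q)$ is small enough, then $a_1,\dots,a_q$ lie in distinct components of $B_1\setminus E$.*

*Proof.* Otherwise there are minimal sets $E_k\to C=C_q$ for which, say, $a_1$ and $a_2$ lie in the same component.

On the closed cell where $i$ is maximal, define
$$\Pi(z)=z-2\operatorname{dist}(z,C)\,a_i.$$
There $\operatorname{dist}(z,C)=\min_{j\ne i}a_{ij}\cdot z$, and $a_{ij}\cdot a_i=1/2$. So $\Pi$ is a Lipschitz retraction onto $C$. Also $|\Pi(z)|\le|z|$, because $a_i\cdot\Pi(z)\ge0$.

Fix $z_0\in B_{1/2}$ in the open face $F_{12}$. The fibre $\Pi^{-1}(z_0)$ consists of two rays, which meet $\partial B_1$ at points $p_1,p_2$ of the open cells $1$ and $2$. For large $k$, a simple polygonal arc $\sigma$ disjoint from $E_k$ joins $p_1$ to $p_2$ through $B_1$.

Let $M=\bar B_1\setminus\sigma$ and $A=\partial B_1\setminus\{p_1,p_2\}\simeq S^{d-1}$. Extend $\sigma$ radially to a closed curve $\hat\sigma$ in $\mathbb R^n\cup\{\infty\}$. Alexander duality gives
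$$H_j(M,A)\cong H^{n-j}(\bar B_1\cup\hat\sigma,\hat\sigma)\cong H^{n-j}(\bar B_1,\sigma)=0$$
for all $j$. So all obstruction groups $H^{j+1}(M,A;\pi_jA)$ vanish. Since $A$ is a connected simple space, there is a retraction $M\to A$ [H, Corollary 4.73].

Restrict this retraction to $E_k\cap\bar B_1$, extend it by Tietze's theorem, and approximate uniformly. We obtain a Lipschitz map $G:\bar B_1\to\bar B_1$ fixing $\partial B_1$ such that $G(E_k\cap\bar B_1)$ misses $\Pi^{-1}(z_0)$. Extend $G$ by the identity.

For small $s>0$, take a $1/s$-Lipschitz cutoff $\chi$ equal to $1$ on $B_1$ and $0$ outside $B_{1+s}$. Put $\Pi_s=\mathrm{id}+\chi(\Pi-\mathrm{id})$. On the $s$-neighbourhood of $C$, this map is $c$-Lipschitz with $c$ independent of $s$.

The map $\Pi_s\circ G$ sends $E_k\cap\bar B_1$ to a compact subset of $(C\cap\bar B_1)\setminus\{z_0\}$. A radial projection from $z_0$ then pushes this image off a fixed small disc $D\subset F_{12}$. Minimality gives
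$$\mathcal H^d(E_k\cap B_1)\le\mathcal H^d(C\cap B_1)-\mathcal H^d(D)+c\,\mathcal H^d(E_k\cap\bar B_{1+s}\setminus B_1).$$
Let $k\to\infty$ using (F1), and then let $s\to0$. This is a contradiction. ∎

Let $\gamma$ denote both the standard Gaussian measure on $\mathbb R^{d+1}$ and its density. We use the following result [MN, Theorems 1.1 and 1.2].

> Let $2\le q\le d+2$. Among partitions $(\Omega_1,\dots,\Omega_q)$ of $\mathbb R^{d+1}$ with prescribed positive Gaussian measures, the minimizers of $\frac12\sum_i\int_{\partial^*\Omega_i}\gamma\,d\mathcal H^d$ are exactly, up to null sets, the Voronoi partitions of $q$ equidistant points that have those measures.

**Proposition 4.** *There is $\varepsilon_1>0$ with the following property. Let $q\ge3$, and let $E\ni0$ be minimal in $\mathbb R^n$ with density at infinity at most $\Theta_q$. Suppose that*
$$\inf_{Q\in O(n)}d_{0,R}(E,QC_q)\le\varepsilon_1\qquad\text{for all }R>1.$$
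*Then $E$ is a copy of $C_q$.*

*Proof.* **Step 1: $E$ lies in a $(d+1)$-dimensional subspace.** Suppose this fails for sets $E_k$ satisfying the hypotheses with $\varepsilon_1\to0$. Put
$$A_k(R)=R^{-1-\alpha}\min_{H'}\sup_{E_k\cap B_R}\operatorname{dist}(\cdot,H'),$$
where $H'$ ranges over linear subspaces of dimension $d+1$. On $(1,\infty)$ this function is bounded, not identically zero, and tends to $0$ at infinity. After dilating, we may assume $A_k(R)\le2\beta_k$ for $R\ge1$, where $0<\beta_k=A_k(1)\to0$. After rotating, $H$ is optimal for $R=1$ and $E_k\to C_q$.

Since $C_q$ spans $H$, the optimal subspaces at radii $2^j$ and $2^{j+1}$ make an angle at most $c\beta_k2^{j\alpha}$. So for a unit vector $e\in N$, the functions $v_k=e\cdot z/\beta_k$ satisfy $|v_k|\le c(1+|z|)^{1+\alpha}$ on $E_k$.

Stationarity gives, for compactly supported $\phi$ and $X$ and with tangential gradients,
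$$\int_{E_k}\nabla v_k\cdot\nabla\phi=0,\qquad\int_{E_k}\big(v_k\operatorname{div}_TX+\nabla v_k\cdot X\big)=0.$$
The first identity bounds $\nabla v_k$ locally in $L^2$. By Allard's theorem [All], the convergence $E_k\to C_q$ is smooth near the open faces. There a subsequence of $v_k$ converges smoothly to a harmonic function $v$, which is $H^1_{\rm loc}$ on each closed face. The $L^2$ bound and (F1) let us pass to the limit in both identities.

The second limit identity says that the edge traces satisfy $\sum v_mn_m=0$, so they are equal. The first gives the weak Neumann condition for their sum. By reflection, $ve$ satisfies (3) and is a Jacobi field. By Proposition 2, $v$ is the restriction of an affine function $\ell$ on $H$.

The affine functions $v_k-\ell\circ\pi_H$ tend to $0$ in $L^1(E_k\cap B_2)$. By the mean value inequality on stationary varifolds, they tend to $0$ uniformly on $E_k\cap B_1$. In particular $\ell(0)=0$. Applying this to a basis of $N$ puts $E_k\cap B_1$ within $o(\beta_k)$ of the graph of a linear map $H\to N$. This contradicts the definition of $\beta_k$.

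So we may assume $E\subset H$. Then $E$ is minimal in $H$, because deformations of $H$ extend to $\mathbb R^n$. At the cost of a constant factor in $\varepsilon_1$, the approximating cones can be taken in $H$. We therefore take $n=d+1$.

**Step 2: $E$ separates.** Let $Q_jC_q$ approximate $E$ in $B_{3\cdot2^j}$, with $Q_0=I$. By Lemma 1(c), we can choose $|Q_{j+1}-Q_j|\le c\varepsilon_1$. Then the segment from $2^jQ_ja_i$ to $2^{j+1}Q_{j+1}a_i$ misses $E$.

Lemma 3, applied at every scale $2^j$, shows that $a_1,\dots,a_q$ lie in distinct components $\Omega_1,\dots,\Omega_q$ of $\mathbb R^{d+1}\setminus E$. Add all other components to $\Omega_1$. Since $\partial\Omega_i\subset E$, these sets have locally finite perimeter.

**Step 3: centring.** For $b\in V$, let $\Phi(b)=\sum_i\gamma(\Omega_i-b)\,a_i$. Let $\Phi_0$ be the same map for the cells of $C_q$. If $i(z)$ is the maximal index at $z$, then $\int a_{i(z)}\,d\gamma=0$. Hence for $b\ne0$,
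$$\Phi_0(b)\cdot b=\int(a_{i(z+b)}-a_{i(z)})\cdot b\;d\gamma(z)>0.$$
Indeed, the integrand is positive almost everywhere on the set where the two indices differ.

For small $\varepsilon_1$, the $\Omega_i$ are close to the cells of $C_q$ on a large ball. So $\Phi(b)\cdot b>0$ for $|b|=1$. By Brouwer's theorem $\Phi(b)=0$ for some $b$, which means $\gamma(\Omega_i-b)=1/q$ for all $i$.

**Step 4: equality.** Each point lies in at most two reduced boundaries. By monotonicity, $\Theta(E,b,r)\le\Theta_q$ for all $r$. These two facts and [MN] give
$$\int_{C_q}\gamma\ \le\ \frac12\sum_i\int_{\partial^*(\Omega_i-b)}\gamma\ \le\ \int_{E-b}\gamma\ \le\ \int_{C_q}\gamma.$$
Equality holds throughout. By the uniqueness statement in [MN], $E$ contains a copy $K$ of $C_q$, and $\mathcal H^d(E\setminus K)=0$. Since $E$ is the support of its measure, $E=K$. ∎

**Proposition 5.** *Let $E_k\ni0$ be $\Lambda_k$-almost minimal in a fixed ball about $0$, with $\Lambda_k\to0$. Suppose that $E_k$ converges there to a member of $\mathcal C$. If $r_k\to0$ and $E_k/r_k\to F$, then $F\in\mathcal C$.*

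*Proof.* After a fixed dilation and rotation, $E_k\to C_q$ in $B_1$ for some $q$. We induct on $q$. By (F1) and (F2), every limit of $E_k/t_k$ with $t_k\to0$ is minimal and has density at infinity at most $\Theta_q$. For $q=2$, monotonicity about a point with a tangent plane shows that such a limit is a plane.

Let $q\ge3$. Define
$$s_k=\sup\{t\le1/2:\ \inf_Qd_{0,t}(E_k,QC_q)\ge\varepsilon_1\},$$
with $s_k=0$ if there is no such $t$. Then $s_k\to0$. Put $t_k=\max(r_k,s_k)$ and pass to a subsequence with $E_k/t_k\to F'$. By Proposition 4, $F'$ is a copy of $C_q$.

If $r_k/t_k\not\to0$, then $F$ is a dilate of $F'$, and we are done. Otherwise $t_k=s_k$, so $F'$ is not a rotation of $C_q$. Thus $0$ is not in its spine, and $F'$ agrees near $0$ with a rotation of $C_p$ for some $p<q$. Apply the induction hypothesis to the sets $E_k/t_k$ and the radii $r_k/t_k$. ∎

## 5. Decay

For $z\in E$ and $K\in\mathcal C$, put
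$$\mathcal E(E,K;z,r)=d_{z,4r}(E,K)+r^{-d}\int_{E\cap B_r(z)}\min_P|\pi_T-\pi_P|,$$
where $P$ ranges over the planes of the faces of $K$ that meet $B_{2r}(z)$. Let $\mathcal E(E;z,r)$ be the infimum over $K\in\mathcal C$.

**Proposition 6.** *For each $\eta>0$ there is $\varepsilon>0$ such that, under the hypotheses of Theorem A,*
$$\mathcal E(E;z,r)\le\eta r^\alpha\qquad\text{for all }z\in E\cap B_{1/2},\ r\le1/20.$$

*Proof.* Suppose that $E_k$ are counterexamples with $\varepsilon_k\to0$, and that the estimate fails at radius $s_k$.

**Step 0: choice of point and scale.** If a sequence as in (F1) converges to a member of $\mathcal C$, then $\mathcal E\to0$ on interior balls of radius bounded below. This follows from (2) near the open faces and from convergence of measures near the rest. Proposition 5 handles radii tending to $0$. Hence
$$\sup\{\mathcal E(E_k;z,r):\ z\in E_k\cap B_{3/4},\ r\le1/20\}\to0.$$

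Put $\delta(z)=3/4-|z|$. Over the same range, choose $(x_k,r_k)$ attaining at least half the supremum of
$$\mathcal E(E_k;z,r)\,\big(\delta(z)/\max(r,s_k)\big)^\alpha.$$
This supremum is finite and at least $4^{-\alpha}\eta$. Let $\beta_k=\mathcal E(E_k;x_k,r_k)\to0$. Then $r_k/\delta(x_k)\to0$ and $\beta_k\ge\eta r_k^\alpha/c$.

Replace $E_k$ by $(E_k-x_k)/r_k$. Since $4\alpha\le\kappa$, the new sets are $\Lambda_k$-almost minimal with $\Lambda_k=o(\beta_k^4)$. So the errors in (1) and (2) are $o(\beta_k^2)$ for fixed test functions.

By Proposition 5, after passing to a subsequence and applying an isometry, $E_k\to C=C_p$ for some $p$. The base points become points $o_k\to o$. The choice of $(x_k,r_k)$ gives
$$\mathcal E(E_k;o_k,1)=\beta_k,\qquad\mathcal E(E_k;z,r)\le4\beta_k\max(1,r)^\alpha.\tag{5}$$
The inequality holds for all $z\in E_k\cap B_R$ and $r\le R$, once $k\ge k(R)$.

**Step 1: growth.** By (5) and Lemma 1(c), for each $j\ge0$ there are copies $C^{k,j}\to C$ of $C$ with $d_{0,2^{j+1}}(E_k,C^{k,j})\le c\beta_k2^{j\alpha}$ for large $k$. Moving $E_k$ by isometries tending to the identity, we may assume $C^{k,0}=C$.

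By Lemma 1(c) again, consecutive copies differ by an isometry that moves $z$ by at most $c\beta_k2^{j\alpha}(2^j+|z|)$. Summing over $j$ gives
$$d_{0,R}(E_k,C)\le c\beta_kR^\alpha\qquad(R\ge1,\ k\ge k(R)).\tag{6}$$

**Step 2: the limit field.** Near an open face with plane $P$, let $u_k(z)=\pi_P^\perp z/\beta_k$. Along a subsequence, $u_k\mathcal H^d|_{E_k}\rightharpoonup u\,\mathcal H^d|_C$ there. By (6), $|u|\le c(1+|z|)^{1+\alpha}$.

Call $(z,r)$ *conical* if $r\le1$ and $C$ agrees in $B_{5r}(z)$ with some $C^z\in\mathcal C$ whose spine contains $z$. For each $z\in C$, this holds for all small $r$.

For a conical pair, choose $z_k\in E_k$ tending to $z$, and $K_k\in\mathcal C$ with $\mathcal E(E_k,K_k;z_k,r)\le5\beta_k$. By (6) and Lemma 1(c), applied in $B_{7r/2}(z)$,
$$K_k=e^{\beta_kZ_k}(C^z)\quad\text{in }B_{3r}(z),$$
where $(Z_k)$ is a bounded sequence of Killing fields. In this ball $E_k$ lies within $20r\beta_k$ of $K_k$. So along any subsequence with $Z_k\to Z$, we have $\limsup|u_k-Z^\perp|\le20r$ locally uniformly on the open faces in $B_{2r}(z)$. Therefore
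$$|u-Z^\perp|\le20r\quad\text{on }C\cap B_{2r}(z).\tag{7}$$

Since $r$ can be arbitrarily small, three things follow: $u$ is continuous on each closed face, its edge values lie in $S$, and $u_k\to u$ locally uniformly on the open faces.

Let $\omega(z,r)$ be the largest oscillation of $u$ on a face within $B_r(z)$. By (7), the gradient of $Z^\perp$ on each face is at most $c(1+\omega/r)$. The faces of $K_k$ are therefore tilted from those of $C^z$ by at most $c\beta_k(1+\omega/r)$ for large $k$. Hence
$$\limsup_k\ \beta_k^{-1}\int_{E_k\cap B_{r/2}(z)}\min_P|\pi_T-\pi_P|\le c\,r^{d-1}\big(r+\omega(z,r)\big),\tag{8}$$
where $P$ ranges over the planes of the faces of $C$ containing $z$.

**Step 3: the open faces.** By (2) and (6), $\int|\pi_T-\pi_P|^2=O(\beta_k^2)$ locally near each open face. For $\nu\perp P$, put $w_k=\nu\cdot u_k$. Its tangential gradient is $\pi_T\nu/\beta_k$. Applying (1) to $X=w_k\phi e$, for constant vectors $e$, gives
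$$\beta_k^{-1}\pi_T\nu\ \mathcal H^d|_{E_k}\to\nabla(\nu\cdot u)\,\mathcal H^d|_P\tag{9}$$
as distributions. Applying (1) to $X=\phi\nu/\beta_k$ then shows that $u$ is harmonic.

We also need an area estimate. Let $B$ be a ball centred on the face with $C=P$ in $4B$. Put $D=B\cap P$ and $G_k=E_k\cap2B\cap\pi_P^{-1}(D)$.

Use the deformation $z\mapsto z-\phi(z)\pi_P^\perp z$, where $\phi$ is a cutoff equal to $1$ on $2B$ and supported in $3B$. Its Jacobian on $E_k$ is at most $1+c|\pi_T-\pi_P|^2+O(\beta_k^2)$. Almost minimality gives
$$\mathcal H^d(G_k)\le\mathcal H^d(\pi_PG_k)+O(\beta_k^2).$$

If $\pi_PG_k$ omitted a point of $D$, a further radial projection would push it into $\partial D$. That would give $\mathcal H^d(G_k)=O(\beta_k^2)$, contrary to (F1). So $\pi_PG_k=D$ for large $k$, and
$$(\pi_P)_\#(\mathcal H^d|_{G_k})-\mathcal H^d|_D\ \text{ is a nonnegative measure of mass }O(\beta_k^2).\tag{10}$$

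**Step 4: the edges.** Near an edge, use coordinates $y$ along it and $x$ orthogonal to it. Fix a test function $\psi(y)$ supported in the edge, and a vector $e$ orthogonal to the edge.

Let $\chi$ decrease smoothly from $1$ to $0$ on $[1/10,1/5]$, and put $\chi_\rho(t)=\chi(t/\rho)$. Choose a smooth $\xi(x)$ supported in $\{|x|<\rho/4\}$ that equals $\chi_\rho(x\cdot n_m)$ near each ray $[0,\infty)n_m$. For small fixed $\rho$, apply (1) to $X=\xi\psi e$:
$$\int_{E_k}\xi\,e\cdot\pi_T\nabla\psi+\sum_{m=1}^3\int_{E_k^m}\psi\,\chi_\rho'(x\cdot n_m)\,e\cdot\pi_Tn_m=o(\beta_k).\tag{11}$$
Here $E_k^m$ is the part of $E_k$ near the $m$-th face.

For the first integral, note that $e\cdot\pi_{P_m}\nabla\psi=0$ for each $m$. Cover the support by $c\rho^{1-d}$ balls $B_{\rho/2}(z)$ centred on the edge, and apply (8). After division by $\beta_k$, the upper limit of the absolute value of this integral is at most $c(\rho+\sup_z\omega(z,\rho))$. This bound tends to $0$ with $\rho$.

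In the other integrals, write
$$e\cdot\pi_Tn_m=e\cdot n_m+\pi_{P_m}^\perp e\cdot\pi_Tn_m+O(|\pi_T-\pi_{P_m}|^2).$$
By (10) and a partition of unity, the first term contributes $-(e\cdot n_m)\int\psi+O(\beta_k^2)$. The leading parts cancel in the sum over $m$. The last term contributes $O(\beta_k^2)$, and the middle term is governed by (9).

Put $f(t)=\sum_m\int e\cdot u(y+tn_m)\,\psi(y)\,dy$. Dividing (11) by $\beta_k$ and letting $k\to\infty$, we find
$$\int\chi_\rho'f'\,dt\to0\qquad\text{as }\rho\to0.$$
Since $u$ is harmonic and locally bounded, $f''$ is bounded near $0$. So $f'(0^+)$ exists, and it must be $0$.

This is the Neumann condition, in the sense of distributions, for the $S$-component of $\mathbf u$. Its even reflection is thus harmonic. The $S^\perp$-component is continuous and vanishes on the edge, so its odd reflection is harmonic. Hence (3) holds, and $u$ is a Jacobi field.

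**Step 5: contradiction.** By Proposition 2, $u=Z_0^\perp$ for a Killing field $Z_0$. Replace $E_k$ by $e^{-\beta_kZ_0}(E_k)$, and move $o_k$ accordingly. Step 2 now applies with $u=0$.

By (7) and Lemma 1(c), each limit $Z$ in Step 2 satisfies $|Z|\le cr$ on $B_{3r}(z)$. So for each conical pair and large $k$, the sets $E_k$ and $C$ are within $cr\beta_k$ of each other in $B_r(z)$. Cover $C\cap\bar B_5(o)$ by finitely many such balls with arbitrarily small radii. This gives $d_{o_k,4}(E_k,C)=o(\beta_k)$.

By (2), the tilt integral near any compact subset of the open faces is $o(\beta_k)$. The rest of $C\cap\bar B_1(o)$ is compact and $\mathcal H^d$-null. By the Vitali covering lemma, it is covered by finitely many balls $B_{r/2}(z)$, with $(z,r)$ conical and $\sum r^d$ arbitrarily small. Apply (8), with $\omega=0$, on these balls.

Altogether $\mathcal E(E_k,C;o_k,1)=o(\beta_k)$, contradicting (5). ∎

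## 6. Parametrization and proof of Theorem A

**Proposition 7.** *Let $E\subset\mathbb R^n$ be closed and $\eta$ small. Suppose that for all $z\in E\cap B_1$ and $r\le1/10$ there is $K\in\mathcal C$ with $d_{z,r}(E,K)\le\eta r^\alpha$.*

(i) *If $d_{0,1}(E,C_q)\le\eta$, there is $\Psi:B_{1/2}\to\mathbb R^n$ with $\|\Psi-\mathrm{id}\|_{C^{1,\alpha}}\le c\eta$ and $E\cap B_{1/2}=\Psi^{-1}(C_q)$.*

(ii) *The same holds for any copy of $C_q$, with $B_{1/c}$ in place of $B_{1/2}$.*

*Proof.* We induct on $q$. Statement (ii) is trivial for $C_1=\emptyset$. Note that rescaling a ball of radius $\rho$ in $B_1$ to unit size replaces $\eta$ by $\eta\rho^\alpha$ in the first hypothesis.

Statement (ii) for $q$ follows from (i) for $q$ and (ii) for $q-1$. If the spine meets $B_{1/8}$ at a point $z_0$, apply (i) in $B_{1/2}(z_0)$. Otherwise use Lemma 1(b). It remains to prove (i), assuming (ii) for $q-1$.

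*The spine.* Fix $y\in L\cap\bar B_{3/4}$ and put $r_j=10^{-j-1}$. Starting from $z_0=y$ and $R_0=I$, we construct cones $K_j=z_j+R_jC_q$, with $R_j$ orthogonal and $\pi_Lz_j=y$, such that
$$d_{z_j,r_j}(E,K_j)\le100\eta r_j^\alpha,\qquad|R_{j+1}-R_j|+|z_{j+1}-z_j|/r_j\le c\eta r_j^\alpha.$$

Given $K_j$, apply the hypothesis with radius $r_j$ at a point of $E$ nearest $z_j$. By Lemma 1(c), the resulting cone agrees in $B_{r_j/4}(z_j)$ with a nearby copy $K_{j+1}$ of $C_q$. Let $z_{j+1}$ be the point of its spine over $y$. This point exists and satisfies the stated bound because the rotations sum to at most $c\eta$. Finally,
$$d_{z_{j+1},r_{j+1}}(E,K_{j+1})\le10\eta r_j^\alpha\le100\eta r_{j+1}^\alpha.$$

In the limit we obtain $\sigma(y)\in E$ and $K_y=\sigma(y)+R_yC_q$ with
$$|\sigma(y)-y|+|R_y-I|\le c\eta,\qquad d_{\sigma(y),r}(E,K_y)\le c\eta r^\alpha\quad(r\le1/20).$$
Choose $R_y$ by a smooth local section of $O(n)\to O(n)/\mathrm{Stab}(C_q)$. Compare $K_y$ and $K_{y'}$ by Lemma 1(c) at scale $10|\sigma(y)-\sigma(y')|$, or by the first bound above if that scale exceeds $1/20$. This shows that $\sigma$ is $2$-Lipschitz and that
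$$|R_y-R_{y'}|\le c\eta|y-y'|^\alpha,\qquad\operatorname{dist}(\sigma(y'),\sigma(y)+R_yL)\le c\eta|y-y'|^{1+\alpha}.$$

The affine maps
$$A_y(z)=\pi_Lz+\pi_L^\perp R_y^{-1}(z-\sigma(y))$$
send $K_y$ onto $C_q$ and $\sigma(y)$ to $y$. They satisfy Whitney's compatibility conditions:
$$|DA_y-DA_{y'}|\le c\eta|y-y'|^\alpha,\qquad|(A_y-A_{y'})(\sigma(y'))|\le c\eta|y-y'|^{1+\alpha}.\tag{12}$$

*Gluing.* Let $\Sigma$ be the image of $\sigma$. For $z\in B_{2/3}\setminus\Sigma$, put $y=\pi_Lz$ and $\rho=|z-\sigma(y)|$. Then $d_{z,\rho/10}(E,K_y)\le c\eta\rho^\alpha$, and $z$ is at distance at least $\rho/2$ from the spine of $K_y$.

Apply Lemma 1(b) and (ii) for $q-1$, and compose with $A_y$. We get a map $\Psi_z$ on $B_{\rho/c}(z)$ such that $E=\Psi_z^{-1}(C_q)$ in that ball and
$$\rho^{-1-\alpha}|\Psi_z-A_y|+\rho^{-\alpha}|D\Psi_z-DA_y|+[D\Psi_z]_\alpha\le c\eta.\tag{13}$$

Let $\Psi=\sum\phi_l\Psi_{z_l}$, where $(\phi_l)$ is a Whitney partition of unity subordinate to these balls. Set $\Psi(\sigma(y))=y$. By (12), the map $\Psi$ also satisfies (13) on each ball. As in Whitney's extension theorem, (12) and (13) give $\|\Psi-\mathrm{id}\|_{C^{1,\alpha}(B_{2/3})}\le c\eta$. In particular $\Psi$ is a diffeomorphism onto its image.

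The transition maps $\Psi_z\Psi_{z'}^{-1}$ preserve $C_q$ and have derivative close to $I$. Since the planes $P_{ij}$ are distinct, they preserve each face. So the sets $E_{ij}=\Psi_z^{-1}(F_{ij})$ do not depend on the chart. Each $F_{ij}$ is convex, so $\Psi(E_{ij})\subset F_{ij}$. Thus $\Psi$ maps $E\cap B_{2/3}$ into $C_q$.

Conversely, let $O$ be the intersection of an open face with $B_{3/5}$. The set $\Psi(E\cap B_{2/3})\cap O$ is nonempty and closed in $O$. It is also open, because a point of $E$ mapped into $O$ lies in no other $E_{ij}$, so $E$ is a $d$-manifold near it. (For $q=2$, $E$ is locally just $\Sigma$.) Since $O$ is connected, it lies in the image. This proves (i). ∎

**Proof of Theorem A.** Apply Proposition 6, and then Proposition 7(i) to the closure of $2E$, with $\eta$ small in terms of $\tau$. This gives $\Psi$.

The tangent cone of $E$ at $z$ is the image under $D\Psi(z)^{-1}$ of the tangent cone of $C_q$ at $\Psi(z)$. By Proposition 6 and Lemma 1(a), it belongs to $\mathcal C$. The two cones have the same number of faces, so they are congruent. The points of type $C_q$ thus form $\Psi^{-1}(L)$, which contains $\Psi^{-1}(0)\in\bar B_\tau$. ∎

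## 7. Consequences

**Proof of Corollary B.** (1) Theorem A, applied in a large ball, gives a point of type $C_q$. Its density equals the density at infinity. By (F2), the set is a cone about that point, and so equals its tangent cone there.

(2) By (F1) and (F2), the Almgren–White stratification theorem [W2] applies. Outside a set of dimension at most $d-3$, every point has a tangent cone $K\times\mathbb R^{d-2}$ with $K\subset\mathbb R^3$. The factor $K$ is minimal [D1, §8]. By [T], the tangent cone is therefore a copy of $C_2$, $C_3$ or $C_4$, and Theorem A applies at a small scale. The set of points with the stated local structure is open. ∎

By [D1, Proposition 14.1], the link of a two-dimensional minimal cone in $\mathbb R^n$ is an *equiangular net*. This means a finite union of disjoint great circles and of great-circle arcs that meet only at their endpoints, in threes, at $120^\circ$.

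**Lemma 8.** *An equiangular net $\Gamma\subset S^{n-1}$ of length less than $4\pi$ lies in a three-dimensional subspace.*

*Proof.* By Crofton's formula, the average of $\#(\Gamma\cap e^\perp)$ over unit vectors $e$ is $\mathrm{length}(\Gamma)/\pi<4$. So some $e^\perp$ avoids the vertices and crosses $\Gamma$ transversally in at most three points $p_i$. Let $\tau_i$ be the unit tangent at $p_i$ pointing into $\{e\cdot z>0\}$.

Along a unit-speed arc $z(s)$ we have $z''=-z$, so $z\wedge z'$ is constant. At each vertex the outgoing tangents sum to zero. Summing over $\Gamma\cap\{e\cdot z>0\}$ gives
$$\sum_ip_i\wedge\tau_i=0.$$
If the sum of two nonzero simple bivectors is simple, their wedge product vanishes, so their planes share a line. It follows that all arcs crossing $e^\perp$ lie in one three-dimensional subspace $W$.

Let $\nu\perp W$, $f=\nu\cdot z$ and $h=e\cdot z$. Define $g=f/h$ on $\Gamma$, with $g=0$ on the crossing arcs, where $f$ vanishes identically. Then $g$ is continuous. The quantity $h^2g'=f'h-fh'$ is constant on each arc, and its outgoing values sum to zero at each vertex. Integration by parts gives $\int_\Gamma h^2(g')^2=0$, so $g$ is locally constant.

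Each component of $\Gamma$ has $\int z=0$, again by $z''=-z$ and the balance at the vertices. So each component meets $e^\perp$. Hence $g=0$, and $\Gamma\subset W$. ∎

The density of $T$ is $\frac3\pi\arccos(-\frac13)<2$. So Lemma 8 reduces the question of [CES, §2.2] to the known case of $\mathbb R^3$, and the answer is yes.

**Proof of Theorem C.** A blow-down is a minimal cone whose link has length less than $4\pi$. By Lemma 8 and [T], it is a copy of $C_2$, $C_3$ or $C_4$. Corollary B(1) gives the classification.

For the second statement, take $E=\{(z,w)\in\mathbb C^2:zw=1\}$, which is smooth and has density $2$ at infinity. Let $p_1,p_2$ be the two coordinate projections. On any real two-plane their Jacobians sum to at most $1$, with equality on complex lines. Each $p_i$ maps $E$ bijectively onto $\mathbb C\setminus\{0\}$.

Let $\varphi$ be a deformation in a ball $\bar B$, extended by the identity. The map $p_i\circ\varphi\circ(p_i|_E)^{-1}$ extends to a continuous self-map of $\mathbb C$ that is the identity outside the compact set $p_i(E\cap\bar B)$. It is onto by degree theory. Thus $p_i\varphi(E\cap\bar B)\supset p_i(E\cap\bar B)$, and
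$$\mathcal H^2(\varphi(E\cap\bar B))\ge\sum_{i=1}^2\mathcal H^2(p_i(E\cap\bar B))=\mathcal H^2(E\cap\bar B).$$
So $E$ is minimal. The same argument works in $\mathbb R^n\supset\mathbb C^2$. ∎

**Remark.** The last example shows that the analogue of Theorem A fails for the union of two orthogonal planes. It conflicts with the exactly orthogonal case of the main theorem as stated in the arXiv version of [L]. No proof in this paper uses [L].
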